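\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=17cm,textheight=23cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{{\boldsymbol{n}}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bw}{\boldsymbol{w}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{pro}{Proposition}
\newtheorem{teh}{Theorem}

\begin{document}

\title{Multiple orthogonal polynomials with convex potentials,\\ hodograph equations and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
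The large-$\bn$ limit of the multiple orthogonal polynomials with weights $e^{-(V(x)-a_jx)/\epsilon}$ is determined for every polynomial $V$ with $V''>0$, uniformly in the number of weights. The hodograph equations of Mart\'{\i}nez Alonso and Medina are shown to have exactly one positive solution. The polynomials and their recurrence coefficients are proved to have expansions to all orders, with leading terms given by that solution. As an application, Gaussian fluctuations and the sine, Airy and Pearcey limits are obtained for the Hermitian matrix model with potential $V$ and a general bounded external source.
\end{abstract}

\begin{center}\begin{minipage}{13cm}
\emph{Key words:} Multiple orthogonal polynomials. Hodograph equations. Random matrices with external source. \emph{PACS numbers:} 02.30.Ik, 02.10.Yn.
\end{minipage}\end{center}

\section{Introduction}

The polynomials orthogonal with respect to a weight $e^{-V(x)/\epsilon}$ satisfy a three-term recurrence relation, whose coefficients obey the string equations of the Hermitian matrix model. For convex $V$ the limit of large degree is well understood. The coefficients have expansions in powers of $\epsilon$, the leading terms solve two algebraic equations, and the eigenvalues have universal local statistics \cite{DKMVZ,KT,BG}.

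A source term leads to the probability measure
\begin{equation}\label{model}
\frac1Z\exp\Big(-\frac1\epsilon\Tr\big(V(M)-AM\big)\Big)\,dM
\end{equation}
on $n\times n$ Hermitian matrices. Let $A$ have distinct eigenvalues $a_1,\dots,a_q$ with multiplicities $\bn=(n_1,\dots,n_q)$. Then $P_\bn(z)=\Ex\det(z-M)$ is the monic multiple orthogonal polynomial of type II defined by \cite{BK}
\begin{equation}\label{orth}
\int_\R P_\bn(x)\,x^l\,w_j(x)\,dx=0\quad(0\le l<n_j),\qquad w_j(x)=e^{-(V(x)-a_jx)/\epsilon}.
\end{equation}
All multi-indices are normal, and one has the recurrence relations \cite{VA}
\begin{equation}\label{rec}
zP_\bn=P_{\bn+\be_j}+\mathrm u_j(\bn)P_\bn+\sum_{k}\mathrm v_k(\bn)P_{\bn-\be_k}.
\end{equation}

Mart\'{\i}nez Alonso and Medina \cite{MM} derived string equations for general exponential weights. They then \emph{assumed} a quasiclassical expansion of the polynomials, and deduced that the limits $u_j,v_j$ of the recurrence coefficients solve a system of hodograph equations. For the weights \eqref{orth} this system is
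\begin{equation}\label{hodo}
Y(u_j)=a_j,\quad v_jY'(u_j)=t_j:=\epsilon n_j,\qquad Y=[V'(E)]_+,\quad E(p)=p+\sum_k\frac{v_k}{p-u_k},
\end{equation}
where $[\ ]_+$ is the polynomial part at infinity. (Their $t_j$ has the opposite sign, and their $H$ is $Y-V'(E)$.) They did not prove the assumption, nor that \eqref{hodo} has a solution in general. The same rational curve underlies the formal expansion of Eynard and Orantin \cite{EO}, and Zinn-Justin \cite{ZJ} had predicted that the local statistics of \eqref{model} are universal.

The Gaussian case has been treated rigorously, first for two eigenvalues \cite{BH,ABK,TW} and then for general sources \cite{Sh,CP}. For other potentials, sources of small rank are covered by \cite{BW}, and the leading order of the free energy follows from \cite{GZ}. See also \cite{JNP} for expansions in convex multi-matrix models. For a source of full rank, the closest results that we know are the following.
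\begin{itemize}
\item Bleher, Delvaux and Kuijlaars \cite{BDK}, and Aptekarev, Lysov and Tulyakov \cite{ALT} in the quartic case, analyze even potentials with $q=2$, $a_1=-a_2$ and $n_1=n_2$.
\item Mart\'{\i}nez-Finkelshtein and Silva \cite{MFS} allow any polynomial potential when $q=2$. Assuming that the zeros remain bounded, they describe the limits of the zero distribution along subsequences.
\item Claeys and Wang \cite{CW} obtain strong asymptotics and universality for convex $V$ when the eigenvalues of $A$ are equally spaced.
\end{itemize}

In this paper $V$ is any polynomial with $V''>0$ and $A$ is any bounded source. No symmetry is required, and $q$ may grow with $n$. Section 2 collects the identities that we need at finite $n$. In Section 3 we prove that \eqref{hodo} has exactly one solution with all $v_j>0$ (Theorem \ref{T1}). Section 4 establishes the quasiclassical expansion to all orders (Theorems \ref{T2} and \ref{T3}). It is uniform in $A$, including the critical sources at which the support of the eigenvalues splits. In Section 5 we obtain the sine kernel wherever the limiting density is positive, and the Airy and Pearcey kernels at edges and cusps (Theorem \ref{T4}).

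We do not use Riemann-Hilbert problems, whose size grows with $q$. The iteration of loop equations follows the scheme of \cite{APS,BG}, and the geometry rests on Biane's description of free convolution with a semicircle \cite{Bi}. The new ingredients are the inequality \eqref{key}, the resulting inversion of the linearized loop equations, and a comparison of the correlation kernel with a double contour integral of the type studied in \cite{CZ}.

We treat only polynomials of type II, and only weights whose exponents differ by linear terms. Convexity cannot simply be dropped, since a double well can produce a curve of positive genus \cite{BDK}. Thus the non-convex cases of \cite{BDK,ALT,MFS} and the non-polynomial potentials of \cite{CW} are not covered.

\section{Recurrence coefficients and loop equations}

Throughout, $V$ is a real polynomial with $V''\ge\kappa>0$ on $\R$, and $V'(x)=cx^d+\cdots$. We leave aside the Gaussian case, so $d\ge3$. We put $N=1/\epsilon$.

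Fix $L>1$. Let $\cM_L$ be the set of positive measures on $[-L,L]$ with mass in $[1/L,L]$. It is convex and weakly compact. We describe the source by
\[
\nu=\sum_j t_j\,\delta_{a_j}\in\cM_L .
\]
Constants $C$ and $O$-terms may depend on $V$ and $L$, but never on $q$, $a_j$ or $n_j$. The symbol $\oint$ includes the factor $1/2\pi i$ and refers to a positively oriented contour. We denote by $\Pi_j$ the spectral projection of $A$ for $a_j$.

\begin{pro}\label{Prec}
The coefficients in \eqref{rec} are
\[
\mathrm u_j(\bn)=\Ex_{\bn+\be_j}\Tr M-\Ex_\bn\Tr M,\qquad \mathrm v_j(\bn)=\operatorname{Cov}_\bn(\Tr\Pi_jM,\Tr M).
\]
\end{pro}
\begin{proof}
The first formula is the coefficient of $z^n$ in \eqref{rec}. Differentiating \eqref{orth} shows that $\epsilon\,\partial_{a_j}P_\bn=-\lambda P_{\bn-\be_j}$, where
$\lambda\int P_{\bn-\be_j}x^{n_j-1}w_j=\int P_\bn x^{n_j}w_j$.
Integrating \eqref{rec} against $x^{n_j-1}w_j$ gives $\lambda=\mathrm v_j$. Comparing leading coefficients, $\mathrm v_j=\epsilon\,\partial_{a_j}\Ex\Tr M$, which is the stated covariance.
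\end{proof}

\begin{pro}\label{Pconc}
There is $r_0$ such that $\mathbb P(\|M\|>r)\le Ce^{-Nr}$ for $r\ge r_0$ and $N\ge1$. For every real Lipschitz function $f$,
\begin{equation}\label{conc}
\Ex\exp\big(\Tr f(M)-\Ex\Tr f(M)\big)\le\exp\big(L\|f\|_{\rm Lip}^2/2\kappa\big).
\end{equation}
\end{pro}
\begin{proof}
Given the other eigenvalues, one eigenvalue has density proportional to $Q(x)^2e^{-NV(x)+N\lambda(x)}$. Here $Q$ is a real polynomial of degree $n-1$. The function $\lambda$ comes from the integral over eigenvectors and is $L$-Lipschitz. Expansion in Legendre polynomials gives $Q(x)^2\le n^2(2|x|)^{2n}\int_{-1}^1Q^2$ for $|x|\ge1$. Hence the density is at most
\[
n^2(2|x|)^{2n}\exp\Big(-N\big(V(x)-L|x|-L-\max_{[-1,1]}V\big)\Big),
\]
and a union bound proves the first claim.

The exponent $N\Tr(V(M)-AM)$ has Hessian at least $N\kappa$ in the Hilbert-Schmidt norm, and $\Tr f(M)$ has Lipschitz constant at most $\sqrt n\,\|f\|_{\rm Lip}$. So \eqref{conc} is the Bakry-\'Emery and Herbst bound for uniformly log-concave measures \cite[Sections 2.3 and 4.4]{AGZ}.
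\end{proof}

Let $I=[-r_1,r_1]$ with $r_1\ge r_0+1$; we fix $r_1$ in Section 3.3. If $\phi$ is holomorphic in a neighbourhood of $I$ with $I$ removed, we write $[\phi]_-(z)=\oint\phi(s)\,ds/(z-s)$, where the contour surrounds $I$ but not $z$. Put
\[
R(z)=(z-M)^{-1},\qquad g_j=\frac1{n_j}\Tr\Pi_jR,\qquad g=\epsilon\Tr R=\sum_jt_jg_j .
\]
Let $F(M)$ be smooth and supported in $\|M\|\le r_1$, with $dF=\Tr(\nabla F\,dM)$. Take $A$ diagonal and integrate $\sum_m\partial_{M_{im}}\big(R_{im}Fe^{-N\Tr(V(M)-AM)}\big)$ over $M$. Since $\partial_{M_{im}}R_{im}=R_{ii}R_{mm}$, we obtain the loop equations
\begin{equation}\label{loop}
\Ex\Big(\big[(V'-a_j-g)\,g_j\big]_-F\Big)=\frac{\epsilon}{n_j}\,\Ex\Tr\big(\Pi_jR\,\nabla F\big).
\end{equation}

\section{The hodograph equations}

\subsection{The Lax function}

For an arbitrary measure $\theta\in\cM_{L'}$ put
\[
E(p)=p+\int\frac{d\theta(u)}{p-u},\qquad Y=[V'(E)]_+,\qquad
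\Omega=\Big\{p\notin\R:\int\frac{d\theta(u)}{|p-u|^2}<1\Big\}.
\]
We have $\im E(p)=\im p\,\big(1-\int d\theta/|p-u|^2\big)$, and $\re E'>0$ in $\Omega$.

Biane \cite{Bi} proved that $\Omega\cap\C^+$ is the region above the graph of a continuous, compactly supported function. He also proved that $E$ maps this region conformally onto $\C^+$, and homeomorphically up to the boundary. Let $\omega:\C\setminus\R\to\Omega$ be the inverse of $E$, and define
\[
y(z)=Y(\omega(z)),\qquad G(z)=V'(z)-y(z).
\]
For real $x$, the symbols $\omega(x)$ and $y(x)$ denote limits from above. The set $\Sigma=\{x:\im\omega(x)>0\}$ lies in an interval $J$ depending only on $L'$, and
\begin{equation}\label{bdry}
\int\frac{d\theta(u)}{|\omega(x)-u|^2}=1\qquad(x\in\Sigma).
\end{equation}
The function $\omega$ is holomorphic off $\overline\Sigma$ and depends continuously on $\theta$. At infinity, $\omega(z)=z+O(1/z)$ and $G(z)=O(1/z)$.

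\begin{pro}\label{Pgeo}
\begin{enumerate}
\item $Y'\ge\kappa$ on $\R$.
\item $G(z)=\int d\mu(x)/(z-x)$, where $\mu$ has the continuous density $\rho(x)=\pi^{-1}\im y(x)$, and
\begin{equation}\label{dens}
\kappa\,\im\omega(x)\le\pi\rho(x)\le\big(\max_JV''\big)\im\omega(x).
\end{equation}
\item There is $\sigma>0$, depending only on $V$ and $L'$, such that
\begin{equation}\label{key}
\re y'(z)\ge\tfrac14V''(\re z)\qquad\text{for }0<|\im z|\le\sigma .
\end{equation}
\end{enumerate}
\end{pro}
\begin{proof}
Cauchy's formula, an integration by parts and a change of variable give
\[
Y'(p)=\oint\frac{V''(s)\,ds}{\omega(s)-p}
\]
on a large circle. For real $p$, the function $1/(\omega(s)-p)$ maps $\C^+$ to $\C^-$ and behaves as $1/s$. It is therefore the Cauchy transform of a probability measure, which proves 1.

Now take $p=\omega(z)$ with $z\in\C^+$, and shrink the circle onto $\overline\Sigma$ across the pole $s=z$. With $Q_x(p)=(p-\omega(x))(p-\overline{\omega(x)})$ we get
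\begin{equation}\label{Gp}
-G'(z)=\int_\Sigma V''(x)\,\frac{\im\omega(x)}{\pi E'(p)\,Q_x(p)}\,dx .
\end{equation}
Integration in $z$ gives a formula of the kind found in \cite{CW} for equally spaced sources:
\[
-\im G(z)=\frac1{2\pi}\int_\Sigma V''(x)\log\left|\frac{\omega(z)-\overline{\omega(x)}}{\omega(z)-\omega(x)}\right|dx .
\]
The logarithm is positive. For $V''\equiv1$ the same formula holds with $G=z-\omega$. Comparing the two proves 2.

To prove 3, suppose first that $\theta$ has finite support, so that $\omega$ is algebraic. Let $x_0,x\in\Sigma$, $p=\omega(x_0)$ and $b=\im p$. By \eqref{bdry},
\begin{equation}\label{Ep}
E'(p)=2ib\int\frac{d\theta(u)}{|p-u|^2(p-u)} .
\end{equation}
For real $u$ we have $\im\big(Q_x(p)/(p-u)\big)=b-b\,Q_x(u)/|p-u|^2$. Hence
\[
\re\big(E'(p)Q_x(p)\big)=2b^2\Big(\int\frac{Q_x(u)}{|p-u|^4}\,d\theta(u)-1\Big)\ge0 .
\]
The inequality is Cauchy-Schwarz, because $\int d\theta/Q_x=\int d\theta/|p-u|^2=1$.

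As $z\to x_0$, the kernel in \eqref{Gp} equals $1/(2\pi i(z-x))$ plus a bounded function. Plemelj's formula therefore gives $\re G'(x_0)\le\frac12V''(x_0)$. On $\R\setminus\overline\Sigma$ we have $G'<0$ by 2. At the finitely many remaining points $G'$ has integrable algebraic singularities, and $G'=O(z^{-2})$ at infinity. So $G'$ is the Poisson integral of its boundary values, and
\[
\re G'(z)\le\frac1{2\pi}\int_J\frac{\im z}{|z-x|^2}\,V''(x)\,dx .
\]
This bound passes to every $\theta$ by approximation. As $\im z\to0$, its right side is at most $\frac12V''(\re z)+o(1)$, while $\re V''(z)=V''(\re z)(1+o(1))$. Both statements are uniform in $\re z$, and \eqref{key} follows.
\end{proof}

By \eqref{key}, the curves $y(\R\pm i\tau)$ are graphs over $\R$ for $0<\tau\le\sigma$. They lie in $\C^\pm$, since $\im y(x+i\tau)\ge\pi\rho(x)+\kappa\tau/4$. Let $\cU_\tau$ be the open region between them, and $\mathcal S_\tau$ the open region between the curves $\omega(\R\pm i\tau)$. Note that $\mathcal S_\tau\supset\C\setminus\Omega$.

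\begin{pro}\label{Puni}
$Y$ maps $\mathcal S_\tau$ conformally onto $\cU_\tau$. In particular, all zeros of $Y'$ lie in $\Omega$.
\end{pro}
\begin{proof}
By \eqref{key}, $y$ is injective on each of the convex sets $0<\pm\im z\le\sigma$, and it maps them into $\C^\pm$. Let $\partial$ be the boundary of the rectangle $|\re z|\le r$, $|\im z|\le\tau$, with $r$ large. Then $Y$ is injective on the Jordan curve $\omega(\partial)$. By the argument principle it maps the interior conformally onto the interior of $y(\partial)$. Now let $r\to\infty$.
\end{proof}

\subsection{Existence and uniqueness}

Let $\mathcal Y$ be the set of real polynomials $Y$ with $Y'>0$ on $\R$ and $\deg(Y-V')\le d-2$. It is open in an affine space of dimension $d-1$. Given $Y\in\mathcal Y$ and $\nu\in\cM_L$, let $u=Y^{-1}:\R\to\R$, and let $\theta$ be the image of $u'\,d\nu$ under $u$. The equations to be solved are
\begin{equation}\label{hodo2}
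Y=[V'(E)]_+,\qquad E(p)=p+\int\frac{u'(a)\,d\nu(a)}{p-u(a)} .
\end{equation}
Let $\nu=\sum t_j\delta_{a_j}$. By Proposition \ref{Pgeo}, the solutions of \eqref{hodo2} then correspond to the real solutions of \eqref{hodo} with all $v_j>0$, through $u_j=u(a_j)$ and $v_j=t_ju'(a_j)$.

Write $\nabla_b$ for the derivative with respect to $\nu$ in the direction $\delta_b$. We call a function of $\nu$ \emph{regular} if all its derivatives $\nabla_{b_1}\cdots\nabla_{b_k}$, $k\ge0$, are jointly continuous in $(\nu,b_1,\dots,b_k)$.

\begin{teh}\label{T1}
For every $\nu\in\cM_L$, equation \eqref{hodo2} has exactly one solution $Y\in\mathcal Y$. It is regular in $\nu$, the measure $\theta$ lies in some fixed $\cM_{L'}$, and
\begin{equation}\label{dG}
\nabla_aG(z)=\partial_z\log\big(\omega(z)-u(a)\big).
\end{equation}
In particular, for distinct real $a_j$ and $t_j>0$, the system \eqref{hodo} has exactly one real solution with all $v_j>0$, and this solution is real analytic in $(a_j,t_j)$.
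\end{teh}
\begin{proof}
Let dots denote a first-order variation of a solution which preserves \eqref{hodo2}, and put $f=\dot Y/Y'$. Then $\dot u=-f(u)$. Since $E=p-\int\partial_a\log(p-u(a))\,d\nu$, we find
\[
\dot E-fE'=-f(p)+\int\partial_u\frac{f(p)-f(u)}{p-u}\,d\theta(u)+\int\frac{u'(a)\,d\dot\nu(a)}{p-u(a)} .
\]
After multiplication by $Y'(p)$, the right side is $\int d\dot\nu/(p-u(a))$ plus a polynomial. On the other hand, $Y-V'(E)$ and its variation are $O(1/p)$, so $Y'\dot E-\dot YE'=O(1/p)$. Therefore
\begin{equation}\label{can}
Y'\dot E-\dot YE'=\int\frac{d\dot\nu(a)}{p-u(a)} .
\end{equation}

Suppose $\dot\nu=0$. The $d-1$ zeros of $Y'$ lie in $\Omega$, where $E'\neq0$. So \eqref{can} shows that $Y'$ divides $\dot Y$. As $\deg\dot Y\le d-2$, we get $\dot Y=0$. Thus the implicit function theorem applies at every solution. It gives the regularity and the analyticity, and \eqref{can} gives \eqref{dG}.

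Next, the set of pairs $(Y,\nu)$ solving \eqref{hodo2} is compact. Indeed, $Y'\ge\kappa$ shows that $\theta$ has mass at most $L/\kappa$, and that its support has diameter at most $2L/\kappa$. For $u\in\supp\theta$, the formula $Y(u)=\oint V'(E(u+s))\,ds/s$ then gives $|Y(u)-cu^d|\le C(1+|u|^{d-1})$. Since $|Y(u)|\le L$, the support is bounded. Hence $Y$ has bounded coefficients, and the mass of $\theta$ is bounded below.

It follows that the number of solutions is finite and constant on $\cM_L$. For $\nu=t\delta_0$ write $\theta=r^2\delta_u$. Then \eqref{hodo} says that $(u,r)$ is a critical point of
\[
\frac1{2\pi}\int_0^{2\pi}V(u+2r\cos\vartheta)\,d\vartheta-2t\log r .
\]
This function is strictly convex and proper on $\R\times(0,\infty)$, so the number is one.
\end{proof}

For $\nu=t\delta_0$, the measure $\mu$ is the usual equilibrium measure of mass $t$. To see this, note that $E$ is invariant under $p\mapsto p^*=u+r^2/(p-u)$. Together with $Y(u)=0$, this gives $V'(E(p))=Y(p)+Y(p^*)$. Hence $2\re G=V'$ on the interval $\Sigma$. The variational inequality outside $\Sigma$ follows by convexity.

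\subsubsection*{Example}

For $V=x^4/4+\kappa x^2/2$ and any source, $Y=p^3+(\kappa+3s_0)p+3s_1$. The problem reduces to the two equations
\[
s_l=\int\frac{u(a)^l\,d\nu(a)}{3u(a)^2+\kappa+3s_0},\qquad l=0,1 .
\]

\subsection{The spectral curve}

From now on $Y,E,\omega,y,G,\mu$ refer to the solution of Theorem \ref{T1}. We choose $I\supset J$ so large that $|y(x)|>L$ for all real $x\notin I$ and all $\nu\in\cM_L$.

By Proposition \ref{Puni}, $u=Y^{-1}$ extends conformally to $\cU_\sigma$. Put $X=E\circ u$. Since $u'(a)/(u(\eta)-u(a))-1/(\eta-a)$ is holomorphic in $\eta$, we have
\begin{equation}\label{X}
X(\eta)=\int\frac{d\nu(a)}{\eta-a}+\Phi'(\eta),\qquad\Phi\text{ holomorphic in }\cU_\sigma .
\end{equation}
Define
\[
\cE(z,\eta)=-c\prod_{Y(p)=\eta}\big(z-E(p)\big).
\]
For $\eta\in\cU_\sigma$ we can write $\cE=(X(\eta)-z)W_\eta(z)$, where $W_\eta(z)=cz^{d-1}+\cdots$ collects the roots $p\neq u(\eta)$. These roots lie outside $\mathcal S_\sigma$, so
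\begin{equation}\label{Wne}
W_\eta(z)\neq0\qquad\text{for }\eta\in\cU_\sigma,\ |\im z|<\sigma .
\end{equation}
For $a\in[-L,L]$, the zeros of $W_a$ are exactly the zeros of $y-a$ in $\C\setminus I$, with the same multiplicities. Therefore
\[
G_a(z):=\frac{W_a(z)}{y(z)-a}=\frac1z+O(z^{-2})
\]
is holomorphic and has no zeros in $\C\setminus I$.

\begin{pro}\label{Pcurve}
We have
\begin{equation}\label{curve}
\cE(z,\eta)=\eta-V'(z)+\int\frac{W_a(z)}{\eta-a}\,d\nu(a),\qquad G=\int G_a\,d\nu(a).
\end{equation}
\end{pro}
\begin{proof}
By \eqref{X}, the two sides of the first identity differ by an entire function of $\eta$. For large $\eta$, the numbers $z_l=E(p_l)$ in the product satisfy $V'(z_l)=\eta+O(|\eta|^{-1/d})$. Hence they differ from the roots of $V'(x)=\eta$ by $O(1/|\eta|)$. This gives $\cE=\eta-V'(z)+O(|\eta|^{-1/d})$, and the entire function vanishes. The second identity is $\cE(z,y(z))=0$.
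\end{proof}

In particular $\mu$ and $\nu$ have the same mass. Subtracting $\cE(w,y(w))=0$ from \eqref{curve} gives
\begin{equation}\label{mixed}
1-\int\frac{G_a(w)}{\eta-a}\,d\nu=\frac{\cE(w,\eta)}{\eta-y(w)},\qquad
\Lambda(z):=1-\int\frac{G_a(z)}{y(z)-a}\,d\nu=-\frac{(\partial_z\cE)(z,y(z))}{y'(z)} .
\end{equation}

\section{The large-$\bn$ limit}

\subsection{The linearized equations}

Let $\cH$ be the space of functions holomorphic on $\widehat\C\setminus I$ and vanishing at infinity. Estimates in $\cH$, and in its analogues with several variables, are understood to be locally uniform.

Let $\Gamma$ be an ellipse with foci $\pm r_1$, contained in $|\im z|<\sigma$. Let $\cH_\Gamma$ be the Banach algebra of H\"older-$\frac12$ functions on $\Gamma$ which extend holomorphically outside $\Gamma$ and vanish at infinity. Put
\[
D_w\phi(z)=\partial_w\frac{\phi(z)-\phi(w)}{z-w},\qquad
B(z,w)=\partial_z\partial_w\log\frac{\omega(z)-\omega(w)}{z-w} .
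\]

\begin{pro}\label{Plin}
For every bounded measurable family $r_a\in\cH$, the system
\begin{equation}\label{lin}
\big[(y-a)\phi_a-G_a\phi\big]_-=r_a,\qquad\phi=\int\phi_a\,d\nu(a),
\end{equation}
has exactly one bounded solution with $\phi_a\in\cH$ and $\phi_a=O(z^{-2})$. For each $\Gamma$ we have $\sup_a\|\phi_a\|_\Gamma\le C_\Gamma\sup_a\|r_a\|_\Gamma$, and the solution operator is regular in $\nu$. If $r_a=D_wG_a$, then $\phi=B(\cdot,w)$.
\end{pro}
\begin{proof}
The first equation says that $\varpi_a=(y-a)\phi_a-G_a\phi-r_a$ is a polynomial, necessarily of degree at most $d-2$. Dividing by $W_a$ and using \eqref{Wne}, we see that it is equivalent to
\begin{equation}\label{WH}
\phi_a=G_a\big[(G_a\phi+r_a)/W_a\big]_- .
\end{equation}
It therefore suffices to invert
\[
T\phi=\phi-\int G_a\big[\phi/(y-a)\big]_-\,d\nu(a)
\]
on $\cH_\Gamma$.

The commutator of $[\ ]_-$ with $G_a$ has an analytic kernel. Hence $T$ is the Toeplitz operator $\phi\mapsto[\Lambda\phi]_-$ plus a compact operator. On $\Gamma$ we have $\Lambda(z)=W_{y(z)}(z)/y'(z)$. By \eqref{Wne} and \eqref{key}, both factors are nonzero and have winding number zero. So $T$ is Fredholm of index zero.

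For large $\eta$, let $z_1,\dots,z_d$ be the zeros of $\cE(\cdot,\eta)$. They are the large solutions of $y(z)=\eta$. Define
\[
(y_*\phi)(\eta)=\sum_l\frac{\phi(z_l)}{y'(z_l)} .
\]
The map $y_*$ is injective on $\cH_\Gamma$. Indeed, $y_*\phi=0$ implies $\oint_\Gamma y^k\phi\,dz=0$ for all $k\ge0$. By Runge's theorem, $u$ is a locally uniform limit of polynomials on $\cU_\sigma$, and $\omega=u\circ y$ on $\Gamma$. Hence $\oint_\Gamma\omega^k\phi\,dz=0$ for all $k\ge0$. Since $\omega\sim z$, all Laurent coefficients of $\phi$ vanish.

Now divide the definition of $\varpi_a$ by $y-a$ and integrate. For any solution of \eqref{lin} this gives
\[
\Lambda\phi=\Psi+\Xi(z,y(z)),\qquad\Psi=\int\frac{r_a\,d\nu}{y-a},\qquad\Xi(z,\eta)=\int\frac{\varpi_a(z)\,d\nu}{\eta-a} .
\]
Since $\Xi$ has degree at most $d-2$ in $z$, we have $\sum_l\Xi(z_l,\eta)/\partial_z\cE(z_l,\eta)=0$. By \eqref{mixed},
\begin{equation}\label{push}
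y_*\phi=y_*(\Psi/\Lambda).
\end{equation}
Taking $r_a=0$ shows that $T$ is injective, hence invertible. The functions $y$, $W_a$ and $G_a$ are regular in $\nu$ by Theorem \ref{T1}. So $T^{-1}$ is regular, and it is uniformly bounded by compactness. As $\Gamma$ is arbitrary, the solution belongs to $\cH$.

For $r_a=D_wG_a$ and $\eta=y(z)$, \eqref{mixed} gives
\[
\Psi=\partial_w\Big(\frac1{z-w}\Big(\frac{\cE(w,\eta)}{\eta-y(w)}-\Lambda(z)\Big)\Big).
\]
Lagrange interpolation gives $\sum_l\cE(w,\eta)/\big((w-z_l)\,\partial_z\cE(z_l,\eta)\big)=1$. Thus \eqref{push} becomes
\[
y_*\phi=\partial_w\Big(\frac1{\eta-y(w)}-y_*\frac1{z-w}\Big).
\]
The partial fraction expansion of $1/(Y(p)-\eta)$ at $p=\omega(w)$ shows that
\[
y_*\frac{\omega'(z)}{\omega(z)-\omega(w)}=\frac1{\eta-y(w)} .
\]
Hence $y_*\phi=y_*B(\cdot,w)$, and $\phi=B(\cdot,w)$.
\end{proof}

\subsection{Expansion of the moments}

Let $\chi(M)=\det\chi_0(M)$, where $\chi_0:\R\to[0,1]$ is smooth, is supported in $I$, and equals $1$ on $[-r_0,r_0]$. By Proposition \ref{Pconc}, $\chi=1$ near $M$ outside an event of exponentially small probability. Put
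\[
h_j=g_j-G_{a_j},\qquad h=g-G=\sum_jt_jh_j .
\]
Let $f$ be holomorphic near $I$, and put $\xi=\Tr f(M)-N\int f\,d\mu=N\oint fh\,dz$. For $0\le s\le1$ and $\bw=(w_2,\dots,w_k)$ define
\[
m_0=\Ex(\chi e^{s\xi}),\qquad m_{k,j}(z,\bw)=\Ex\Big(\chi e^{s\xi}h_j(z)\prod_{l=2}^kh(w_l)\Big),\qquad m_k=\sum_jt_jm_{k,j}.
\]

We apply \eqref{loop} to $F=\chi e^{s\xi}\prod_lh(w_l)$. We use $\nabla h(w)=\epsilon R(w)^2$, $R(z)R(w)^2=D_wR(z)$, $\nabla\xi=f'(M)$ and $[(y-a)G_a]_-=0$. The result is
\begin{align}\label{hier}
\big[(y-a_j)m_{k,j}-G_{a_j}m_k\big]_-={}&m_{k+1,j}(z,z,\bw)+\epsilon s\big[f'\,(G_{a_j}m_{k-1}(\bw)+m_{k,j})\big]_-\nonumber\\
&+\epsilon^2\sum_{l=2}^kD_{w_l}\big(G_{a_j}m_{k-2}(\bw_l)+m_{k-1,j}(\cdot,\bw_l)\big)+O(\epsilon^\infty),
\end{align}
where $\bw_l$ is $\bw$ without $w_l$. The last term comes from $\nabla\chi$. The estimate is immediate for $s=0$. For $s>0$ it follows by Cauchy-Schwarz from the bound on $e^{s\xi}$ in the next proof.

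\begin{pro}\label{Papriori}
We have $m_0=O(1)$ and $m_{k,j}=O(\epsilon^{k-1})$. Moreover, let $\tilde f$ be a real Lipschitz function on $\R$ which equals $\re f$ on $I$. Then
\begin{equation}\label{expb}
\Ex\,e^{\Tr\tilde f(M)}\le C\,e^{N\int\tilde f\,d\mu},
\end{equation}
where $C$ depends on $\|\tilde f\|_{\rm Lip}$ and on a bound for $f'$ in a fixed neighbourhood of $I$.
\end{pro}
\begin{proof}
Take $s=0$, and let $\beta=\max_j\|m_{1,j}\|_\Gamma$. The functions $h_j$ are bounded on the support of $\chi$. By Proposition \ref{Pconc}, $h-m_1$ is $O(\epsilon)$ in every $L^p(\chi\,d\mathbb P)$. So $m_{2,j}(z,z)=m_{1,j}m_1+O(\epsilon)$. Equation \eqref{hier} with $k=1$ and Proposition \ref{Plin} now give
\[
\beta\le C(\beta^2+\epsilon).
\]
For small $\epsilon$ this excludes the value $\beta=1/2C$.

Replace $A$ by $\lambda A$, $0\le\lambda\le1$. The inequality holds for all $\lambda$ with the same $C$, and $\beta$ is continuous in $\lambda$. At $\lambda=0$ all $m_{1,j}$ coincide by unitary invariance. They tend to zero with $\epsilon$, because the mean eigenvalue distribution converges to the equilibrium measure \cite{AGZ,BG}. Hence $\beta<1/2C$ for all $\lambda$, and so $\beta\le2C\epsilon$.

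Thus $h$ is $O(\epsilon)$ in every $L^p(\chi\,d\mathbb P)$, and $\Ex\Tr\tilde f(M)=N\int\tilde f\,d\mu+O(1)$. With \eqref{conc} this proves \eqref{expb}. In particular $e^{s\xi}$ is bounded in every $L^p(\chi\,d\mathbb P)$. H\"older's inequality gives the remaining bounds.
\end{proof}

Below, $\sim$ denotes an asymptotic series to all orders as $\epsilon\to0$, uniform in $\nu\in\cM_L$.

\begin{teh}\label{T2}
There are regular functions $C_r(f;\nu)$ such that
\[
\Ex\big(\chi\,e^{\Tr f(M)}\big)\sim\exp\Big(\frac1\epsilon\int f\,d\mu+\frac12\oint\!\!\oint f(z)f(w)B(z,w)\,dz\,dw+\sum_{r\ge1}\epsilon^rC_r(f;\nu)\Big).
\]
The expansion is uniform for $f$ bounded and holomorphic in a fixed neighbourhood of $I$.
\end{teh}
\begin{proof}
Solve \eqref{hier} for $m_{k,j}$ by Proposition \ref{Plin}, and substitute the result into itself repeatedly. Give a term containing $\epsilon^rm_k$ the weight $r+k/2$. Each substitution raises the weight by at least $\frac12$. By Proposition \ref{Papriori}, a term of weight $\varrho$ with $k\ge1$ is $O(\epsilon^{\varrho-1/2})$. So, to any prescribed order, only finitely many terms remain, and they are multiples of $m_0$:
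\begin{equation}\label{mexp}
m_{k,j}\sim m_0\sum_{r\ge k}\epsilon^r\,m_k^{(r)}(a_j;\nu).
\end{equation}
The sum starts at $r=k$, because lowering the index by one costs at least one power of $\epsilon$. The coefficients are polynomial in $s$, continuous in $a_j$ and regular in $\nu$. For $s=0$ only even powers occur.

The coefficient $m_1^{(1)}$ solves \eqref{lin} with $r_a=s[f'G_a]_-=s\oint f(w)D_wG_a\,dw$. Hence $\int m_1^{(1)}d\nu=s\oint f(w)B(z,w)\,dw$. Finally, $\partial_sm_0=N\oint fm_1\,dz$. By \eqref{mexp} this is a linear differential equation for $m_0$, with bounded coefficient and arbitrarily small remainder. Integrating from $m_0|_{s=0}=1+O(\epsilon^\infty)$ to $s=1$ proves the theorem.
\end{proof}

\subsection{Polynomials and recurrence coefficients}

Put $S(z)=\int\log(z-x)\,d\mu(x)$. This is the classical action of \cite{MM}. It satisfies their classical string equation $S'=V'-Y(\omega)$, and $\nabla_aS=\log(\omega-u(a))$ by \eqref{dG}. We can now prove their quasiclassical assumption for $P_\bn$.

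\begin{teh}\label{T3}
There are regular functions $P^{(r)},U_r,\widetilde U_r$ such that
\begin{align}
P_\bn(z)&\sim\sqrt{\omega'(z)}\;e^{S(z)/\epsilon}\Big(1+\sum_{r\ge1}\epsilon^rP^{(r)}(z;\nu)\Big),\label{Pas}\\
\mathrm u_j(\bn)&\sim u(a_j;\tilde\nu)+\sum_{r\ge1}\epsilon^{2r}U_r(a_j;\tilde\nu),\qquad\tilde\nu=\nu+\frac\epsilon2\,\delta_{a_j},\nonumber\\
\mathrm v_j(\bn)&\sim t_j\Big(u'(a_j;\nu)+\sum_{r\ge1}\epsilon^{2r}\widetilde U_r(a_j;\nu)\Big).\nonumber
\end{align}
The first expansion is uniform on closed subsets of $\widehat\C\setminus I$. In particular,
\[
\mathrm u_j(\bn)=u_j+O(\epsilon),\qquad\mathrm v_j(\bn)=v_j\big(1+O(\epsilon^2)\big),
\]
where $(u_j,v_j)$ is the positive solution of \eqref{hodo}.
\end{teh}
\begin{proof}
Apply Theorem \ref{T2} to $f(x)=\log(1-x/z)$. Two integrations by parts and Cauchy's formula show that the double integral equals $\log\omega'(z)$. The cutoff is removed by Cauchy-Schwarz, using \eqref{expb} for a Lipschitz majorant of $2\re f$ which equals it on $I$. This proves \eqref{Pas}.

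Now take $s=0$ in \eqref{mexp}. It gives $\epsilon\,\Ex\Tr M\sim\int x\,d\mu+\sum_{r\ge1}\epsilon^{2r}e_r(\nu)$ with $e_r$ regular. Insert this in Proposition \ref{Prec} and use Taylor's formula about $\tilde\nu$. Only even powers of $\epsilon$ remain. The leading term is $\nabla_{a_j}\int x\,d\mu$, which equals $u(a_j)$ by \eqref{dG}.

Next, Proposition \ref{Prec} gives
\[
\mathrm v_j=t_j\,\epsilon^{-2}\oint\!\!\oint zw\,\big(m_{2,j}(z,w)-m_{1,j}(z)m_1(w)\big)\,dz\,dw+O(\epsilon^\infty),
\]
which has an expansion in even powers. The leading coefficient $m_2^{(2)}$ solves \eqref{lin} with $r_a=D_wG_a$. Its integral against $w$ solves \eqref{lin} with $r_a=G_a$ and $\phi=\oint wB\,dw=\omega'-1$. By \eqref{WH}, this solution is $\phi_a=G_a[\omega'/(y-a)]_-$. Therefore
\[
\oint z\,\phi_a\,dz=\oint_\Gamma\frac{\omega'\,dz}{y-a}=\oint_{\omega(\Gamma)}\frac{dp}{Y(p)-a}=u'(a).\qedhere
\]
\end{proof}

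\section{Applications: random matrices with an external source}

\subsection{The eigenvalue density}

In this section $N\to\infty$ and the source measures $\nu_N$ converge to some $\nu\in\cM_L$. Objects attached to $\nu_N$ carry the index $N$ when the distinction matters.

By Theorems \ref{T2} and \ref{T3}, the eigenvalues of $M$ and the zeros of $P_\bn$, each counted with weight $\epsilon$, have the limiting density $\rho$. Real analytic linear statistics are asymptotically Gaussian with covariance kernel $B$, even when the support of $\rho$ is disconnected.

Let $x_0\in\supp\mu$ and $\eta_0=y(x_0)$. Assume that $\rho(x_0)>0$ or that $\eta_0\notin\supp\nu$. Then
\begin{equation}\label{order}
X(\eta)=x_0+\gamma(\eta-\eta_0)^k+\cdots,\qquad\gamma\neq0,\quad k\in\{1,2,3\}.
\end{equation}
Indeed, if $\rho(x_0)>0$, then \eqref{Ep} gives $\re E'(\omega(x_0))>0$, so $k=1$. Otherwise $p=\omega(x_0)$ is real, $E'(p)=0$ by \eqref{bdry}, and $E'''(p)=-6\int d\theta/(p-u)^4<0$. So either $k=2$, which is a square root edge, or $k=3$ and $\gamma<0$, which is a cube root cusp.

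If $\nu$ has $q$ atoms, the assumption holds at every point of $\supp\mu$, because $\int d\theta/|\omega(x_0)-u|^2\le1$. Moreover $\Sigma$ has at most $q$ components. To see this, note that $\re\omega$ maps $\Sigma$ homeomorphically onto $\{p\in\R:\sum v_j/(p-u_j)^2>1\}$. By convexity, each component of this set contains some $u_j$.

\subsection{Laplace transforms}

Here we work with $\nu_N$ and drop the index. We assume that $A$ has simple eigenvalues $a_1,\dots,a_n$. The eigenvalues of $M$ form a determinantal process \cite{ZJ,BK} with kernel
\[
K(x,x')=\sum_{i=1}^n\pi_i(x)\,e^{-NV(x)}e^{Na_ix'},\qquad\deg\pi_i<n,\quad\int\pi_iw_j\,dx=\delta_{ij}.
\]
This kernel extends continuously to sources with multiple eigenvalues.

We will use the known formula for the mean ratio of two characteristic polynomials \cite{DF}, in the form
\begin{equation}\label{ratio}
\cR(z,w):=\frac{e^{N(V(w)-V(z))}}{z-w}\,\Ex\frac{\det(z-M)}{\det(w-M)}
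=\frac{e^{N(V(w)-V(z))}}{z-w}+\int_\R K(z,s)\frac{e^{N(V(w)-V(s))}}{w-s}\,ds .
\end{equation}
To verify it, let $\mathcal P\phi=\sum_i\pi_i\int\phi\,w_i$. By Andr\'eief's identity, the mean ratio is the determinant of $\phi\mapsto\mathcal P\big(\frac{z-x}{w-x}\phi\big)$ on polynomials of degree less than $n$. This map sends $(x-w)x^l$ to $(x-z)x^l$ for $l\le n-2$. So its determinant is the value at $z$ of the image of $1$, and this gives \eqref{ratio}.

Put $\varphi=V-S$, so that $\varphi'=y$. Define $\psi$ by $\psi(y(z))=zy(z)-\varphi(z)$ for $|\im z|<\sigma$, $z\notin I$. Then $\psi'=X$. By \eqref{X}, with a suitable constant in $\Phi$,
\begin{equation}\label{psi}
e^{N\psi(\eta)}=e^{N\Phi(\eta)}\prod_i(\eta-a_i)\qquad(\eta\in\cU_\sigma).
\end{equation}
By \eqref{key}, for real $s$ and $0<|\im z|\le\sigma$,
\begin{equation}\label{convex}
\re\big(\varphi(z+s)-\varphi(z)-s\,y(z)\big)\ge\kappa s^2/8 .
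\end{equation}
Fix $\tau=\sigma/2$, and write $\widehat\Theta(\eta)=\int_\R\Theta(x)e^{N\eta x}dx$.

\begin{pro}\label{Plap}
Let $\Theta$ be holomorphic on $|\im z|\le\tau$, with $\Theta e^{NV}=O(|z|^n)$ at infinity and $\widehat\Theta(a_i)=0$ for all $i$. Suppose that $|\Theta|\le|e^{-N\varphi}|$ on $|\im z|=\tau$. Then
\[
|\widehat\Theta(\eta)|\le CN^{-1/2}|e^{N\psi(\eta)}|\qquad(\eta\in\overline{\cU_\tau}).
\]
At vertical distance $s$ beyond a boundary point of $\cU_\tau$, the bound at that point holds with an extra factor $e^{-N\tau s}$. Furthermore, the transform $F$ of $P_\bn e^{-NV}$ satisfies
\begin{equation}\label{F}
F(\eta)=N^{-1/2}e^{N\psi(\eta)}\big(\sqrt{2\pi u'(\eta)}+o(1)\big)\qquad\text{uniformly in }\cU_\tau .
\end{equation}
\end{pro}
\begin{proof}
By \eqref{psi}, $\widehat\Theta e^{-N\psi}$ is holomorphic in $\cU_\tau$. For $\eta=y(z)$, move the path of integration to the horizontal line through $z$, and apply \eqref{convex}. For fixed $N$ this shows that $\widehat\Theta e^{-N\psi}$ is bounded in $\cU_\tau$. On the boundary it gives the bound $CN^{-1/2}$, and the maximum principle extends this bound to the interior. Integration along the same lines $\im z=\pm\tau$ gives the extra factor.

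For $F$ and $|\im z|=\tau$, rescale the variable of integration by $N^{-1/2}$. By \eqref{Pas}, \eqref{convex} and dominated convergence, $N^{1/2}Fe^{-N\psi}$ differs by $o(1)$ from $\sqrt{2\pi\omega'(z)/y'(z)}=\sqrt{2\pi u'(\eta)}$. This is uniform in $z$, since by \eqref{key} both quantities tend to zero as $z\to\infty$, uniformly in $N$. The maximum principle now gives \eqref{F}.
\end{proof}

For $|\im w|=\sigma$, the proposition applies to $\Theta=C^{-1}e^{-N\varphi(w)}\cR(\cdot,w)$. Indeed, the right side of \eqref{ratio} shows that the transform vanishes at each $a_i$. The bound on $|\im z|=\tau$ is \eqref{expb} with $\tilde f(x)=\log|z-x|-\log|w-x|$.

\subsection{Local statistics}

Let $x_0,\eta_0,k,\gamma$ be as in \eqref{order} for the limit measure $\nu$. If $k\ge2$, assume that a fixed neighbourhood of $\eta_0$ contains no eigenvalue of $A$. This is automatic when the $a_j$ are fixed and the $t_j$ have positive limits. If $k=2$ we take $\gamma>0$, since the other sign reduces to this one by reflection.

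By Hurwitz's theorem there is a unique point $\eta_N\to\eta_0$ with $X_N(\eta_N)=x_0$ if $k=1$, and with $X_N^{(k-1)}(\eta_N)=0$ if $k\ge2$. It is real in the second case. Put $x_N=X_N(\eta_N)$ and
\[
\delta_N=\frac1{N\rho(x_0)}\quad(k=1),\qquad\delta_N=|\gamma|^{1/(k+1)}N^{-k/(k+1)}\quad(k=2,3).
\]
If $k=3$, we assume that $(N/|\gamma|)^{1/2}X_N'(\eta_N)$ has a finite limit $\varsigma$, which is the Pearcey parameter.

\begin{teh}\label{T4}
Let $x=x_N+\delta_N\xi$ and $x'=x_N+\delta_N\xi'$. Then, uniformly for $\xi,\xi'$ in compact subsets of $\R$,
\[
\delta_N\,e^{N(x-x')\re\eta_N}K(x,x')\longrightarrow
\begin{cases}
\dfrac{\sin\pi(\xi-\xi')}{\pi(\xi-\xi')},&k=1,\\[3mm]
\displaystyle\frac1{(2\pi i)^2}\int\!\!\int\frac{e^{\Theta_k(\zeta)-\xi\zeta-\Theta_k(\zeta')+\xi'\zeta'}}{\zeta-\zeta'}\,d\zeta'\,d\zeta,&k=2,3.
\end{cases}
\]
For $k=2$ this is the Airy kernel: $\Theta_2=\zeta^3/3$, and $\zeta,\zeta'$ run upwards along the rays of arguments $\pm\pi/3$ and $\pm2\pi/3$, respectively. For $k=3$ it is the Pearcey kernel \cite{BH,TW}: $\Theta_3=\varsigma\zeta^2/2-\zeta^4/4$, $\zeta$ runs up the imaginary axis, and $\zeta'$ comes in from $\pm e^{i\pi/4}\infty$ and goes out to $\pm e^{-i\pi/4}\infty$.
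\end{teh}
\begin{proof}
By continuity we may perturb each $A$ so that its eigenvalues are simple. Put
\[
\ell=N^{-1/(k+1)},\qquad e(x)=\big|e^{N(\psi_N(\eta_N)-x\eta_N)}\big| .
\]

\emph{Step 1: contours.} For the limit measure let $H(\eta)=\re\big(\psi(\eta)-x_0\eta+\varphi(x_0)\big)$. It vanishes at $\eta_0$ and $\bar\eta_0$.

Let $\cD$ be the vertical line through $\eta_0$, oriented upwards. Along it, $\partial H/\partial\im\eta=-\im X$. By Proposition \ref{Puni} and the formula for $\im E$, we have $\im X<0$ for $0<\im\eta<\im\eta_0$, and $\im X>0$ above $\eta_0$. Hence $H<0$ on $\cD\cap\overline{\cU_\tau}$, except at $\eta_0$ and $\bar\eta_0$.

For $z=s+i\beta$ in a bounded part of $0\le\beta\le\tau$, \eqref{convex} and the boundedness of $y$ give
\[
H(y(z))=\re\big(\varphi(x_0)-\varphi(z)-(x_0-z)y(z)\big)\ge\kappa(s-x_0)^2/8-C\beta .
\]
Take the parabola $\beta=\lambda(s-x_0)^2$, $|s|\le r_1+1$, with $\lambda>0$ small, and join its ends vertically to the real axis. Its image under $y$ and the conjugate curve form a closed contour $\cC\subset\cU_\tau$ around all the $a_i$. We orient it positively. On it $H>0$, except at $\eta_0$ and $\bar\eta_0$. For $k\ge2$ it is pinched at $\eta_0$ into two loops.

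Near $\eta_0$, the set $H=0$ bounds $2k+2$ sectors of alternating sign. We deform each arc of $\cD$ and $\cC$ within its sector, so that it starts with a segment of the bisector. The sectors are identified from $y(z)-\eta_0\approx((z-x_0)/\gamma)^{1/k}$:
\begin{itemize}
\item For $k=1$, the two contours cross at $\eta_0$ and at $\bar\eta_0$.
\item For $k=2$, the segments of $\cD$ have arguments $\pm\pi/3$, and those of the left loop have arguments $\pm2\pi/3$. The two segments of the right loop coincide and cancel.
\item For $k=3$, $\cD$ stays vertical, and the segments of $\cC$ have arguments $\pm\pi/4$ and $\pm3\pi/4$.
\end{itemize}
Finally we move the segments so that they start at $\eta_N$ and $\bar\eta_N$.

By Theorem \ref{T1}, $\re\psi_N\to\re\psi$ uniformly on the bounded parts of these contours in $\overline{\cU_\tau}$. The only exception is the point where $\cD$ crosses $\R$ when $k=1$. There we need only an upper bound, and it follows from \eqref{psi} because $|\eta-a_i|$ increases with $|\im\eta|$. On the segments we use Taylor's formula and $N\delta_N\le C/\ell$. If $\Delta$ denotes the distance from $\eta$ to $\{\eta_N,\bar\eta_N\}$, we obtain
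\begin{equation}\label{desc}
\begin{aligned}
\big|e^{N(\psi_N(\eta)-x\eta)}\big|&\le C\,e(x)\,e^{-(\Delta/\ell)^{k+1}/C}&&\text{on }\cD\cap\overline{\cU_\tau},\\
\big|e^{-N(\psi_N(\eta)-x'\eta)}\big|&\le C\,e(x')^{-1}e^{-(\Delta/\ell)^{k+1}/C}&&\text{on }\cC .
\end{aligned}
\end{equation}
From now on all functions refer to $\nu_N$.

\emph{Step 2: an explicit kernel.} Define the entire functions
\[
\varkappa_\pm(w,\eta)=N\int_0^{\pm\infty}(P_\bn e^{-NV})(w+s)\,e^{N\eta s}\,ds,\qquad\varkappa_+-\varkappa_-=NF(\eta)e^{-N\eta w}.
\]
Since $F(a_i)=0$, both signs give the same function $k_i=\varkappa_\pm(\cdot,a_i)$. The product $k_ie^{NV}$ has polynomial growth in horizontal strips, and $\widehat k_i=F/(\eta-a_i)$. By \eqref{F}, the zeros of $F$ inside $\cC$ are exactly the $a_i$, and they are simple. Put
\begin{equation}\label{K0}
K^0(w,x')=\sum_i\frac{k_i(w)\,e^{Na_ix'}}{F'(a_i)}=\oint_\cC\frac{e^{Nx'\eta}}{F(\eta)}\,\varkappa_+(w,\eta)\,d\eta .
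\end{equation}
As $\widehat k_i(a_j)=F'(a_i)\delta_{ij}$, we have $\int K(x,s)K^0(s,x')\,ds=K(x,x')$. Hence \eqref{ratio} and Cauchy's formula give
\begin{equation}\label{comp}
K(x,x')-K^0(x,x')=\oint_{|\im w|=\sigma}\cR(x,w)\,K^0(w,x')\,dw .
\end{equation}
To justify the exchange of integrals, one multiplies $K^0(w,x')$ by $e^{-\lambda w^2}$ and lets $\lambda\downarrow0$. The bounds of the next step provide the domination.

\emph{Step 3: the difference is negligible.} Fourier inversion along $\cD$, Proposition \ref{Plap} and \eqref{desc} give
\begin{equation}\label{Rb}
|\cR(x,w)|\le CN^{1/2}\ell\;e(x)\,|e^{N\varphi(w)}|\qquad(|\im w|=\sigma).
\end{equation}
Let $\alpha=\re y(w)$. By \eqref{Pas} and \eqref{convex},
\begin{equation}\label{kb}
|\varkappa_\pm(w,\eta)|\le C\,|e^{-N\varphi(w)}|\min\big(N^{1/2},|\alpha-\re\eta|^{-1}\big)\qquad\text{if }\pm(\alpha-\re\eta)\ge0 .
\end{equation}
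For $\eta\in\cC$, the integral of this minimum over $w$ is at most $C\log N$, by \eqref{key} and $d\ge3$. Also, \eqref{F} and \eqref{desc} give
\[
\Big|\frac{e^{Nx'\eta}}{F(\eta)}\Big|\le\frac{CN^{1/2}}{e(x')}\quad\text{on }\cC,\qquad\int_\cC\Big|\frac{e^{Nx'\eta}}{F(\eta)}\Big|\,|d\eta|\le\frac{CN^{1/2}\ell}{e(x')} .
\]

On the part of $\cC$ where $\re\eta>\alpha$, replace $\varkappa_+$ in \eqref{K0} by $\varkappa_-+NFe^{-N\eta w}$. The last summand can be integrated exactly. It contributes $\pm e^{N(x'-w)\eta}/(2\pi i(x'-w))$ at each point where $\cC$ crosses the line $\re\eta=\alpha$. At such a point \eqref{kb} holds for both signs, so
\[
|e^{N(x'-w)\eta}|=\Big|\frac{e^{Nx'\eta}}{F(\eta)}\Big|\,\frac{|\varkappa_+-\varkappa_-|}N\le\frac{C\,|e^{-N\varphi(w)}|}{e(x')} .
\]
The integral over $\alpha$ of the number of crossings is at most the length of $\cC$, and $|d\alpha|\ge\kappa|dw|/4$. Since $N^{1/2}\ell\ge1$, we conclude that
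\[
\int_{|\im w|=\sigma}|K^0(w,x')\,e^{N\varphi(w)}|\,|dw|\le\frac{CN^{1/2}\ell\log N}{e(x')} .
\]
Together with \eqref{comp} and \eqref{Rb}, this gives
\[
\delta_N\,\frac{e(x')}{e(x)}\,|K(x,x')-K^0(x,x')|\le C\delta_NN\ell^2\log N\le C\ell\log N\longrightarrow0 .
\]
Here $e(x')/e(x)=e^{N(x-x')\re\eta_N}$ is the factor in the statement.

\emph{Step 4: the limit of $K^0$.} Fourier inversion for $k_i$ and the residue theorem give
\[
K^0(x,x')=\frac N{(2\pi i)^2}\int_\cD\!\int_\cC\frac{F(\eta)}{F(\eta')}\,\frac{e^{N(x'\eta'-x\eta)}}{\eta-\eta'}\,d\eta'\,d\eta+\frac N{2\pi i}\int_{\cD'}e^{N(x'-x)\eta}\,d\eta,
\]
where $\cD'$ is the part of $\cD$ inside $\cC$. The contours meet only at $\eta_N$ and $\bar\eta_N$, at nonzero angles, so $1/(\eta-\eta')$ is integrable. The tails of $\cD$ are exponentially small by Proposition \ref{Plap}.

Let $k=1$. By \eqref{F} and \eqref{desc}, the first term is $O(N^{1/2})\,e(x)/e(x')$, which is negligible after multiplication by $\delta_N$. The path $\cD'$ joins $\bar\eta_N$ to $\eta_N$, so the second term equals
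\[
\frac{e(x)}{e(x')}\,\frac{\sin\big(N(x-x')\im\eta_N\big)}{\pi(x-x')} .
\]
Since $\im\eta_N\to\pi\rho(x_0)$, this gives the sine kernel.

Let $k=2$ or $3$. Then $\cD'$ is empty. Substitute $\eta=\eta_N+\zeta/(N\delta_N)$, and similarly for $\eta'$. We have
\[
N\big(\psi_N(\eta)-\psi_N(\eta_N)-x_N(\eta-\eta_N)\big)\longrightarrow\Theta_k(\zeta),
\]
and the ratio of the amplitudes in \eqref{F} tends to $1$. The bounds \eqref{desc} justify dominated convergence, which gives the stated integrals.
\end{proof}

The exponential factor in Theorem \ref{T4} is a conjugation of the kernel. Therefore all rescaled correlation functions of \eqref{model} converge to those of the sine, Airy or Pearcey process.

\end{document}
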